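\documentclass[journal,onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Random Matrices from Linear Codes and the Rigidity of Pseudo-random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph with $n$ vertices and average degree $r$ has too few edges to be generically rigid in a dimension much above $n-\sqrt{n^2-nr}$. Krivelevich, Lew and Michaeli conjectured that the random graph $G(n,p)$ attains this bound asymptotically whenever $np/\log n\to\infty$. We prove the conjecture and show that randomness is not needed: the bound is attained by all $r$-regular graphs whose nontrivial eigenvalues are $o(r)$. The proof uses a matrix-valued Stieltjes transform for random matrices built from linear codes of dual distance at least 5. We also prove the minimum degree conjecture of the same authors exactly in dimensions above $(1/2+o(1))n$, and up to an additive error $O(\sqrt{n\log n})$ in all dimensions.
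\end{abstract}

\begin{IEEEkeywords}
Generic rigidity, random graph, expander, linear code, dual distance, Stieltjes transform.
\end{IEEEkeywords}

\section{Introduction}

Rigidity theory asks when the lengths of the edges of a graph placed in $\R^d$ prevent its vertices from moving, other than by isometries. For generic placements the answer depends only on the graph and on $d$, and it is decided by the rank of the rigidity matrix \cite{AR}. Lower bounds for this rank are hard to prove, because the position of one vertex appears in many entries.

Random matrix theory has tools for dependent entries. Chan and Xiong \cite{CX} proved the semicircle law for normalized Gram matrices of random codewords of a linear code, assuming only that its dual distance is at least 5. They remove one codeword by the Schur complement formula and control the resulting quadratic form by fourth moments, which the dual distance provides.

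In this paper we carry out that argument with matrix coefficients. It yields an estimate for ranks, which we use to find the largest dimension in which a random or pseudo-random graph is rigid.

\subsection{Statement of Main Results}

Let $G=(V,E)$ be a graph with $n$ vertices, adjacency matrix $A$ and minimum degree $\delta(G)$. A family of vectors is \emph{generic} if its coordinates are algebraically independent over $\mathbb{Q}$. For $1\le d<n$, the graph is \emph{$d$-rigid} if, for generic $z:V\to\R^d$, the linear system
\begin{equation}\label{rig}
\ip{z_u-z_v}{\dot z_u-\dot z_v}=0,\qquad uv\in E,
\end{equation}
in the unknowns $\dot z_u\in\R^d$ has rank $dn-\binom{d+1}{2}$. Let $d(G)$ be the largest such $d$, or $0$ if there is none. Then $G$ is $d$-rigid for all $1\le d\le d(G)$. Two necessary conditions for $d$-rigidity are
\begin{equation}\label{nec}
\delta(G)\ge d,\qquad |E|\ge dn-\binom{d+1}{2}.
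\end{equation}

Our first result says that for pseudo-random graphs these are asymptotically the only obstructions. Write $J$ for the all-one matrix and $\|\cdot\|$ for the operator norm.

\begin{theorem}\label{main}
For every $\ep>0$ there is $\xi>0$ with the following property. If $G$ has $n$ vertices, $0<r\le n$ and $\|A-\frac rnJ\|\le\xi r$, then
\[
\left|\,d(G)-\min\left\{\delta(G),\ n-\sqrt{n^2-nr}\right\}\right|\le\ep r .
\]
\end{theorem}

For $G(n,p)$ with $np\ge\log n$ we have $\|A-pJ\|=O(\sqrt{np})$ with probability tending to 1 \cite[Theorem 5.2]{LR}. If moreover $np/\log n\to\infty$, then $\delta(G)=(1-o(1))np$ by Chernoff's bound. Theorem \ref{main} then gives
\begin{equation}\label{gnp}
\frac{d(G(n,p))}{(1-\sqrt{1-p})\,n}\to1\quad\text{in probability}.
\end{equation}
This proves the conjecture of Krivelevich, Lew and Michaeli \cite{KLM1}.

Our second result concerns arbitrary dense graphs. In \cite{KLM2} it is conjectured that $G$ is $d$-rigid as soon as
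\[
\delta(G)\ge f(n,d):=\max\left\{\frac{n+d}{2}-1,\ 2d-\frac{d(d+1)}{n}\right\}.
\]
The first term is needed for $d$-connectivity, and the second for the edge count in (\ref{nec}).

\begin{theorem}\label{mindeg}
Let $1\le d<n$. A graph $G$ on $n$ vertices is $d$-rigid in each of the following cases:

(a) $\delta(G)\ge f(n,d)+6\sqrt{n\log n}$;

(b) $\delta(G)\ge f(n,d)$ and $d\ge\min\left\{\frac{3n}{4}-1,\ \frac n2+4n^{3/4}(\log n)^{1/4}\right\}$.
\end{theorem}

We do not prove the exact form of this second conjecture outside the range in (b).

\subsection{Examples}

For an $r$-regular graph, $\|A-\frac rnJ\|$ is the second largest absolute value of an eigenvalue. Theorem \ref{main} therefore has the following consequences.
\begin{itemize}
\item The Paley graph on $n$ vertices has $d(G)=(1-2^{-1/2}+o(1))n$, the same as $G(n,1/2)$.
\item For $r\ge r_0(\ep)$, every non-bipartite $r$-regular Ramanujan graph has $d(G)\ge(1/2-\ep)r$, whatever its number of vertices. The constant $1/2$ is optimal.
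\item For fixed $r\ge r_0(\ep)$, the same bound holds for a random $r$-regular graph with probability tending to 1, since its nontrivial eigenvalues are at most $2\sqrt{r-1}+o(1)$ in absolute value \cite{Fr}.
\end{itemize}

\subsection{Techniques and relation to previous work}

The threshold for $d$-rigidity of $G(n,p)$ with fixed $d$ was found by Lew, Nevo, Peled and Raz \cite{LNPR}. For growing $d$, the strongest earlier results known to us date from 2024 and 2025. Peled and Peleg \cite{PP} proved (\ref{gnp}) when $p=o(n^{-1/2})$. Jord\'an, Liu and Vill\'anyi \cite{JLV} obtained $d(G(n,1/2))\ge(7/32-o(1))n$. Bounds of the right order, with small constants, were proved for binomial and regular random graphs in \cite{KLM3}. For regular graphs with second eigenvalue $\lambda$, the bound of \cite{KLM1} has order $\min\{r/\lambda,\,r/\log r\}$. The minimum degree conjecture was proved in \cite{JLV} for $d\le n/29$, and that paper shows that $\delta(G)\ge n/2+d$ always suffices.

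To prove Theorem \ref{main} we colour the vertices at random and give each colour its own $K$ coordinates, where $K$ is a large constant. The problem then splits into bipartite problems of the kind studied in \cite{SC,KNN}. With one coordinate per colour this is essentially the partition method of \cite{KLM1,KLM3}, which loses a constant factor. We show that the loss disappears as $K\to\infty$.

When $r$ is comparable to $n$, the bipartite pieces are dense and the quadratic term in (\ref{nec}) matters. We compute their rank by the method of \cite{CX} (see also \cite{BZ} for the role of quadratic forms). The outcome is Theorem \ref{tech}. Subspace conditions like its hypothesis occur in \cite{LMS,BCDZ}. What we need is an estimate that allows the dimensions of the subspaces to be as large as the length of the code. When $r=o(n)$, the pieces have few short cycles and we count non-backtracking walks instead. In both cases we pass from rank to implied distances by sprinkling, as in \cite{LNPR,PP}.

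Theorem \ref{mindeg} is used to assemble the pieces. Its proof is a dimension count, independent of the rest. It starts from the duality between rigidity and symmetric tensors described in \cite{BDGGZ}.

Section \ref{pre} collects the preliminaries. In Section \ref{s1} we state Theorem \ref{tech} and deduce Theorem \ref{main} from it and Theorem \ref{mindeg}. Theorems \ref{mindeg} and \ref{tech} are proved in Sections \ref{s2} and \ref{s3} respectively.

\section{Preliminaries}\label{pre}

\subsection{Motions and strains}

Let $x,w:V\to\R^D$. The \emph{strain} of $w$ at $x$ is the symmetric matrix
\[
Z_{uv}=\ip{x_u}{w_v}+\ip{w_u}{x_v}.
\]
We call $w$ a \emph{motion} of $(G,x)$ if $Z_{uv}=0$ for all $uv\in E$. Suppose that the $x_u$ span $\R^D$. If $Z=0$, then every linear relation among the $x_u$ holds among the $w_u$. It follows that $Z=0$ exactly when $w_u=Mx_u$ for a skew-symmetric matrix $M$.

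The next lemma is the usual equivalence of spherical and Euclidean rigidity.

\begin{lemma}\label{sph}
$G$ is $d$-rigid if and only if, for some spanning $x:V\to\R^{d+1}$, every motion of $(G,x)$ whose strain has zero diagonal has zero strain. In that case every generic $x$ has this property.
\end{lemma}

\begin{proof}
The property says that these motions form a space of dimension $\binom{d+1}{2}$, the least possible value. This dimension is smallest at generic $x$, and it is unchanged when each $x_u$ is multiplied by a nonzero scalar. So we may take $x_u=(z_u,1)$ with $z$ generic. Then $Z_{uu}=0$ means $w_u=(\dot z_u,-\ip{z_u}{\dot z_u})$ for some $\dot z_u$, and $Z_{uv}=-\ip{z_u-z_v}{\dot z_u-\dot z_v}$. This is the system (\ref{rig}).
\end{proof}

We use two further facts.
\begin{itemize}
\item[(R1)] If $\Lambda$ is a linear map and $w$ is a motion of $(G,\Lambda x)$, then $\Lambda^Tw$ is a motion of $(G,x)$ with the same strain. This is immediate from the definition.
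\item[(R2)] Adding a vertex of degree at least $d$ to a $d$-rigid graph preserves $d$-rigidity, since it raises the rank of (\ref{rig}) by $d$.
\end{itemize}

Now fix $K$ and generic vectors $g_v\in\R^K$. Let $B$ be a bipartite graph with sides $X$ and $Y$. A pair $(u,v)\in X\times Y$ is \emph{linked in $B$} if $Z_{uv}=0$ for every motion of $(B,g)$. A linked pair stays linked when vertices or edges are added. For every $K\times K$ matrix $M$ there is a motion with zero strain on $X\times Y$, namely
\begin{equation}\label{triv}
w_u=-M^Tg_u\quad(u\in X),\qquad w_v=Mg_v\quad(v\in Y).
\end{equation}

\subsection{Consequences of the spectral condition}

Put $\lambda=\|A-\frac rnJ\|$. Let $N(u)$ be the neighbourhood of $u$, and let $e(S,T)$ count the adjacent ordered pairs in $S\times T$. Applying $A-\frac rnJ$ to indicator vectors gives
\begin{equation}\label{mix}
\left|e(S,T)-\frac rn|S||T|\right|\le\lambda\sqrt{|S||T|},\qquad \sum_v(\deg v-r)^2\le\lambda^2n .
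\end{equation}
In particular, for nonempty $S\subset V$,
\begin{equation}\label{avg}
G[S]\text{ has average degree at most } r|S|/n+\lambda .
\end{equation}
All singular values of $A$ but the largest are at most $\lambda$, and $\Tr A^2\le n(r+\lambda)$. Hence
\begin{equation}\label{cyc}
\Tr A^{2j}\le(r+\lambda)^{2j}+\lambda^{2j-2}n(r+\lambda),\qquad j\ge2 .
\end{equation}
If $G$ has an edge, then $A-\frac rnJ$ has entries $1-r/n$ and $-r/n$, so $\lambda\ge1/2$. Otherwise $\lambda=r$. Thus $\lambda=o(r)$ forces $r\to\infty$.

\subsection{Linear codes of dual distance at least 5}

Let $\mathcal C\subset\mathbb F_2^K$ be a linear code whose dual has no nonzero word of weight at most 4. For a uniformly random $c\in\mathcal C$, we call $q=K^{-1/2}((-1)^{c_i})_{i\le K}$ a \emph{random normalized codeword}. By orthogonality of characters, a product of two or four distinct coordinates of $q$ has mean zero. Therefore, for $i<j$ and $i'<j'$,
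\begin{equation}\label{four}
\E\,q_iq_jq_{i'}q_{j'}=\begin{cases}K^{-2}&\text{if }(i,j)=(i',j'),\\0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Concentration}

We use McDiarmid's inequality \cite{McD}: if $F$ is a function of $h$ independent variables, and changing one of them changes $F$ by at most 1, then $\P(F\le\E F-\theta)\le e^{-2\theta^2/h}$. We also use Hoeffding's bound \cite{Ho}: a hypergeometric variable with at most $n$ draws exceeds its mean by $\theta$ with probability at most $e^{-2\theta^2/n}$.

\section{Proof of Theorem \ref{main}}\label{s1}

\subsection{Problem set-up}

Write
\[
d_*=n-\sqrt{n^2-nr}=\frac{r}{1+\sqrt{1-r/n}}\in[r/2,r],\qquad \mu=\min\{\delta(G),d_*\}.
\]
It suffices to show that $d(G)=\mu+o(r)$ along every sequence of graphs with $\lambda=o(r)$. Passing to a subsequence, we assume $r/n\to p\in[0,1]$.

Colour the vertices independently and uniformly with $t$ colours, and let $V_1,\dots,V_t$ be the colour classes. We say that $(u,v)$ is \emph{linked in $G$} if $u\in V_i$ and $v\in V_j$ for some $i\ne j$, and $(u,v)$ is linked in the bipartite graph $G[V_i,V_j]$.

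\begin{proposition}\label{link}
Fix $p\in[0,1]$, $0<\ep\le1/20$ and $\gamma>0$. The following holds for every sufficiently large fixed $K$. Along any sequence with $\lambda=o(r)$, $r/n\to p$ and $t=(1-\ep+o(1))d_*/K$, the expected number of ordered pairs that are not linked in $G$ is at most $(\gamma+o(1))n^2$.
\end{proposition}

Since $t\to\infty$, pairs of equal colour are negligible. In proving Proposition \ref{link} we may therefore take a uniformly random pair $u\ne v$ and condition on $u\in V_1$ and $v\in V_2$.

The case $p>0$ rests on the following estimate, which we assume for now.

\begin{theorem}\label{tech}
Let $W_1,\dots,W_a$ be independent random subspaces of $\R^m$, each taking finitely many values. Suppose that for some $0<\ep<1$,
\begin{equation}\label{stab}
\sum_{u=1}^a\E\dim(W_u\cap U)\le(1-\ep)K\dim U\quad\text{for all subspaces }U\subset\R^m .
\end{equation}
Let $q_1,\dots,q_a$ be random normalized codewords of a binary linear code of length $K$ and dual distance at least 5, independent of each other and of the $W_u$. Then
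\[
\E\dim\Big\{(y_u)\in\bigoplus_uW_u:\ \sum_uq_u\otimes y_u=0\Big\}\le19\,\ep^{-1}K^{5/6}m .
\]
\end{theorem}

\subsection{Proof of Proposition \ref{link} for $p>0$}

Put $\kappa=(1-\ep)(1-\sqrt{1-p})$ and $p_0=2\kappa-\kappa^2$, so that $0<\kappa<p_0<p$. As $n\to\infty$, the numbers $|V_1|-1$ and $|V_2|-1$ converge in law to Poisson variables of mean $K/\kappa$. Since $\|A-pJ\|=o(n)$, the graph induced on any fixed number of uniformly random vertices converges in law to a binomial random graph of density $p$ \cite{CGW}.

It therefore suffices to prove the following. Let $K\to\infty$, let $a,b=(1+o(1))K/\kappa$, and let $B(p)$ be the binomial random bipartite graph with sides $|X|=a$ and $|Y|=b$. Then a given pair is linked in $B(p)$ with probability $1-o(1)$.

Fix $p_1\in(\kappa,p_0)$. We first show that the equations $Z_{uv}=0$ on the edges of $B(p_1)$ are almost independent. Let
\[
W=\Big\{y\in\R^Y:\sum_vy_vg_v=0\Big\},\qquad W_u=W\cap\R^{N(u)}\quad(u\in X),
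\]
so that $\dim W=b-K$. Collecting the coefficients of each unknown, we see that a linear dependency among the equations is a family $y_u\in W_u$ with $\sum_ug_u\otimes y_u=0$.

Let $U\subset W$ be a subspace. Let $\nu(j)$ be the mean of $\dim(U\cap\R^S)$ over the $j$-element sets $S\subset Y$. The function $S\mapsto\dim(U\cap\R^S)$ is supermodular, so $\nu$ is convex. Any $K$ of the $g_v$ are independent, so $\nu(j)=0$ for $j\le K$. Also $\nu(b)=\dim U$. Hence $\nu(j)\le\frac{(j-K)_+}{b-K}\dim U$, and
\[
\sum_{u\in X}\E\dim(W_u\cap U)\le\frac{a\,\E(\mathrm{Bin}(b,p_1)-K)_+}{b-K}\dim U=\left(\frac{p_1-\kappa}{p_0-\kappa}+o(1)\right)K\dim U .
\]
Theorem \ref{tech} applies in the space $W$. If the $g_u$, $u\in X$, are replaced by random normalized codewords, the dependencies have expected dimension $o(K^2)$. For generic $g_u$ the dimension is no larger. So the expected rank $\varrho(p_1)$ of the equations of $B(p_1)$ is $(p_1-o(1))ab$.

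On the other hand, (\ref{triv}) gives $\varrho(p)\le K(a+b)-K^2=(p_0+o(1))ab$. Let $\varphi(s)$ be the probability that the equation of a given pair is not spanned by those of the other edges of $B(s)$. Then $\varphi$ is nonincreasing and $\varrho'(s)=ab\,\varphi(s)$. Consequently
\[
(p-p_0)\varphi(p)\le\frac{\varrho(p)-\varrho(p_1)}{ab}\le p_0-p_1+o(1).
\]
Letting $p_1\uparrow p_0$ gives $\varphi(p)\to0$, as required. \qed

\subsection{Proof of Proposition \ref{link} for $p=0$}

Now $m:=n/t\to\infty$ and $r/t\to\ell:=2K/(1-\ep)$. For $\alpha,\beta\in[1-\ep/2,1]$, put each vertex independently into $X$ with probability $\alpha/t$, into $Y$ with probability $\beta/t$, and into neither otherwise. Note that $\alpha\ell,\beta\ell\ge(2+\ep)K$. Let $\mathcal M(X,Y)$ be the space of motions of $(G[X,Y],g)$. Below, $c$ denotes positive constants depending only on $\ep$.

\begin{lemma}\label{few}
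If $K$ is large, then $\E\dim\mathcal M(X,Y)\le e^{-cK}m$ for all large $n$, uniformly in $\alpha,\beta$.
\end{lemma}

\begin{proof}
We may take the $g_v$ to be independent standard Gaussian vectors, which are almost surely generic. Let $E'$ be the edge set of $G[X,Y]$. Its expected size is at most $(\ell+o(1))m$. To a motion $w$ attach the vector $y\in\R^{E'}$ given by
\[
y_{uv}=\ip{w_u}{g_v}=-\ip{g_u}{w_v}\qquad(u\in X,\ v\in Y).
\]
For a vertex $u$ of $G[X,Y]$, let $P_u$ be the orthogonal projection of the coordinate space of the edges at $u$ onto $\{(\ip{z}{g_v})_{uv\in E'}:z\in\R^K\}$. Then $y$ is fixed by both $P^X=\bigoplus_{u\in X}P_u$ and $P^Y=\bigoplus_{v\in Y}P_v$.

Call $e\in E'$ \emph{bad} if one of its ends has degree above $2\ell$ in $G[X,Y]$, or if $P^X_{ee}$ or $P^Y_{ee}$ exceeds $1/(2+\ep/2)$. Otherwise call it \emph{good}.

By (\ref{mix}), a random vertex of $G$, and each end of a random edge of $G$, has degree $(1+o(1))r$ in probability. Conditionally on the vertex or edge being present in $G[X,Y]$, its degrees there lie in $[(2+3\ep/4)K,\,2\ell]$ except with probability $e^{-cK}+o(1)$, by Chernoff's bound. At a vertex of degree $j$ in this range, $P_u$ projects onto a uniformly random $K$-dimensional subspace of $\R^j$. A diagonal entry has the law of $\sum_{i\le K}\omega_i^2/\sum_{i\le j}\omega_i^2$ with independent standard Gaussians $\omega_i$. It therefore exceeds $1/(2+\ep/2)$ with probability at most $e^{-cK}$.

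So the expected number of bad edges is at most $(e^{-cK}+o(1))m$. The same bound holds for the expected dimension of the kernel of $w\mapsto y$, which is at most $K$ times the number of vertices of degree below $K$.

It remains to bound the dimension of the space of vectors $y$ that are fixed by $P^X$ and $P^Y$ and vanish on the bad edges. Define a matrix $Q^X$ on the good edges by
\[
Q^X_{ee}=0,\qquad Q^X_{ef}=\frac{P^X_{ef}}{1-P^X_{ee}}\quad(f\ne e),
\]
and define $Q^Y$ likewise. Since $P^X$ is a projection,
\[
\sum_f(Q^X_{ef})^2\le\frac{P^X_{ee}}{1-P^X_{ee}}\le\vartheta:=\frac1{1+\ep/2},
\]
and the same holds for $Q^Y$. Our vectors $y$ are fixed by $Q=(Q^XQ^Y)^s$ for every $s$. Their dimension is thus at most the squared Frobenius norm $\|Q\|_F^2$.

Row $e$ of $Q$ is a sum over non-backtracking walks $e=e_0,e_1,\dots,e_{2s}$ of good edges. If these walks end at distinct edges, the row has squared norm at most $\vartheta^{2s}$. Otherwise $e$ lies in a connected set of at most $4s+1$ good edges that contains a cycle. By (\ref{cyc}), the expected number of cycles of a fixed length $2j$ in $G[X,Y]$ is at most $t^{-2j}\Tr A^{2j}=O(1)+o(m)=o(m)$. Good edges have ends of degree at most $2\ell$. So the exceptional rows have expected number $o(m)$, and their norms are bounded in terms of $s$ and $\ell$. Therefore
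\[
\E\|Q\|_F^2\le(\ell\vartheta^{2s}+o(1))m,
\]
and a large fixed $s$ completes the proof.
\end{proof}

Call a vertex $u\notin X\cup Y$ \emph{left-free} for $(X,Y)$ if $|N(u)\cap Y|\ge K$ and for every $w\in\mathcal M(X,Y)$ there is a matrix $L_u(w)$ such that
\[
w_v=L_u(w)g_v\quad\text{for all }v\in N(u)\cap Y .
\]
Call $v\notin X\cup Y$ \emph{right-free} if $|N(v)\cap X|\ge K$ and for every $w\in\mathcal M(X,Y)$ there is $R_v(w)$ such that $w_u=-R_v(w)^Tg_u$ for all $u\in N(v)\cap X$. These matrices are unique and depend linearly on $w$. The space $\mathcal M(X,Y)$ and the maps $L_u,R_v$ are defined over the field $\mathbb K$ generated by the coordinates of $g$ on $X\cup Y$.

\emph{Step 1: most vertices are free.} Let $\mathcal F(X,Y)$ be the space of restrictions to $Y$ of the motions. It consists of those $(w_v)_{v\in Y}$ such that $\ip{g_u}{\sum_vy_vw_v}=0$ for every $u\in X$ and every relation $\sum_{v\in N(u)\cap Y}y_vg_v=0$. Hence it decreases as $X$ grows.

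Suppose that $u\notin X\cup Y$ and $\mathcal F(X\cup\{u\},Y)=\mathcal F(X,Y)$. Take $w\in\mathcal F(X,Y)$ and a relation $y$ on $N(u)\cap Y$, both defined over $\mathbb K$. As $g_u$ is generic over $\mathbb K$, we get $\sum_vy_vw_v=0$. By linearity this holds for all $w$ and $y$. So $u$ is left-free provided that $|N(u)\cap Y|\ge K$.

Differentiating the product measure gives
\[
-\frac{\partial}{\partial\alpha}\E\dim\mathcal F(X,Y)\ge\frac1t\sum_{u\in V}\P\big(u\notin X\cup Y,\ \mathcal F(X\cup\{u\},Y)\ne\mathcal F(X,Y)\big).
\]
The same holds with the two sides exchanged. Integrate both inequalities over $[1-\ep/2,1]^2$ and apply Lemma \ref{few}. We find $(\alpha,\beta)$ at which both probabilities, averaged over the vertex, are at most $4\ep^{-1}e^{-cK}$. Fix this choice.

A random vertex lies in $X\cup Y$, or has fewer than $K$ neighbours in $X$ or in $Y$, with probability at most $e^{-cK}+o(1)$. Thus, for large $n$, a random vertex is both left-free and right-free with probability at least $1-\zeta$, where $\zeta=\zeta(K,\ep)>0$ tends to 0 as $K\to\infty$.

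\emph{Step 2: $L_u=R_v$ on most edges.} Let $u,v$ be adjacent in $G$. Suppose that $u$ is left-free and $v$ is right-free for $(X,Y)$, and that $u$ is also left-free for $(X,Y\cup\{v\})$. Any $w\in\mathcal M(X,Y)$ extends to a motion in $\mathcal M(X,Y\cup\{v\})$ by $w_v=R_v(w)g_v$. The last assumption then gives $w_v=L_u(w)g_v$. As $g_v$ is generic over $\mathbb K$, we conclude that $L_u=R_v$.

By (\ref{mix}) and the Cauchy--Schwarz inequality, each of the first two assumptions fails for at most $(1+o(1))\sqrt\zeta\,nr$ adjacent pairs in expectation. For the third, move $v$ from outside $X\cup Y$ into $Y$. This shows that the expected number of adjacent pairs with $v\notin X\cup Y$ for which it fails is at most
\[
\frac t\beta\sum_u\E\big[\,|N(u)\cap Y|\cdot\mathbf 1\{u\text{ is not left-free for }(X,Y)\}\big]\le2t\sqrt{2\ell^2n\cdot\zeta n}\le3\sqrt\zeta\,nr .
\]
Here we used $\sum_u\E|N(u)\cap Y|^2\le(\ell^2+\ell+o(1))n$. So $L_u=R_v$ for at least $(1-5\sqrt\zeta-o(1))nr$ adjacent pairs in expectation.

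\emph{Step 3: $L_u=R_v$ for most pairs.} For a linear map $M$, let $S_M$ be the set of left-free $u$ with $L_u=M$, and $T_M$ the set of right-free $v$ with $R_v=M$. By (\ref{mix}),
\[
\sum_Me(S_M,T_M)\le\frac rn\sum_M|S_M||T_M|+\lambda n .
\]
Hence a uniformly random pair $u\ne v$ satisfies $L_u=R_v$ with probability at least $1-5\sqrt\zeta-o(1)$.

Such a pair is linked in $G[X\cup\{u\},Y\cup\{v\}]$. Indeed, given a motion of this graph, let $M$ be the common value of $L_u$ and $R_v$ at its restriction. The edges from $u$ to $Y$ force $w_u=-M^Tg_u$, and those from $v$ to $X$ force $w_v=Mg_v$. So $Z_{uv}=0$.

Finally, condition the colouring on $u\in V_1$ and $v\in V_2$, and keep the other vertices of $V_1$ and $V_2$ independently with probabilities $\alpha$ and $\beta$. The resulting sets have the law of $(X,Y)$ given $u,v\notin X\cup Y$, an event that contains the event $L_u=R_v$. So $(u,v)$ is linked in $G$ with probability at least $1-5\sqrt\zeta-o(1)$. \qed

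\subsection{Proof of Theorem \ref{main}}

For the upper bound let $d=d(G)$. By (\ref{nec}) we have $d\le\delta(G)$ and
\[
(d-d_*)(2n-d-d_*)\le n(\lambda+1).
\]
Suppose $d>d_*$. If $r\le n/2$, this gives $d-d_*\le2(\lambda+1)$. If $r>n/2$, it gives $(d-d_*)^2\le2r(\lambda+1)$. In both cases $d\le\mu+o(r)$.

For the lower bound fix $0<\ep\le1/20$. We show that $d(G)\ge\mu-10\ep r$ for large $n$, so we may assume $\mu\ge10\ep r$. Take $K\ge2\ep^{-3}$ large enough for Proposition \ref{link} with $\gamma=\ep^4$, and put
\[
t=\lfloor(1-\ep)d_*/K\rfloor,\qquad h=\lfloor(1-3\ep)\mu\rfloor,\qquad d=\lfloor h-4\ep r\rfloor-1 .
\]
For large $n$ we have $d\ge\mu-8\ep r$ and $h\le(1-\ep)Kt$. We prove that $G$ is $d$-rigid.

For $v\in V_i$ let $x_v=e_i\otimes g_v\in\R^t\otimes\R^K$. The vectors $x_v$, $v\in S$, have rank
\[
\rk(S)=\sum_i\min\{K,|S\cap V_i|\}.
\]
Suppose $|S|=h$. By Chebyshev's inequality, a given vertex of $S$ shares its colour with $K$ or more others with probability at most $1/(\ep^2K)$. So $\E\rk(S)\ge(1-\ep/2)h$, and McDiarmid's inequality gives
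\begin{equation}\label{spread}
\P\big(\rk(S)<h-\ep r\big)\le e^{-\ep^2h/2}=o(1).
\end{equation}

\emph{Step 1: a well-coloured core.} For a set $I$ of colours, let $\rk_I$ be the sum defining $\rk$ with the terms $i\in I$ omitted. Let $C_I$ be the largest subset of $V$ such that
\[
\rk_I(N(u)\cap C_I)\ge h-3\ep r\quad\text{for all }u\in C_I .
\]
It exists because this property is preserved by unions. Put $C=C_\emptyset$, so that $C_I\subset C$. From now on $I$ is a fixed set of $\lfloor\ep t\rfloor$ colours.

By (\ref{spread}), the set $B=\{u:\rk(N(u))<h-\ep r\}$ has size $o(n)$ with probability $1-o(1)$. Enlarge $B$ by repeatedly adding a vertex with more than $\ep r$ neighbours in the current set. The process stops within $|B|$ steps. Otherwise we would obtain $2|B|$ vertices with average degree above $\ep r$, contrary to (\ref{avg}). Since $\rk_I\ge\rk-\ep r$, the complement of the final set lies in $C_I$. Thus $|C_I|=n-o(n)$ with probability $1-o(1)$.

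\emph{Step 2: most pairs are linked in $G[C]$.} Reveal which vertices have a colour in $I$, and reveal the colours of all other vertices. This determines $C_I$, and hence the set $V'$ of its vertices with a colour in $I$. With probability $1-o(1)$ we have $|V'|=(\ep+o(1))n$. The colours on $V'$ are still independent and uniform on $I$.

The graph $G[V']$ satisfies the spectral condition with $r'=r|V'|/n$ and the same bound $\lambda=o(r')$. Its value of $d_*$ is $(\ep+o(1))d_*$. So Proposition \ref{link} applies to $G[V']$ with $|I|$ colours.

From now on, \emph{linked} means that both vertices lie in $C$ and are linked in $G[C]$. We have shown that at most $(\gamma\ep^2+o(1))n^2$ pairs with both colours in $I$ are not linked, in expectation. By symmetry among the colours, the expected total number of pairs that are not linked is at most $2\gamma n^2$.

\emph{Step 3: a rigid seed.} Let $T$ be a uniformly random $h$-element subset of $V$, independent of the colouring. Let $W$ be the set of vertices linked to all but at most $\ep^2h$ vertices of $T$. Then $W\subset C$, and for large $n$,
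\[
\E|V\setminus W|\le2\ep^2n,\qquad \E|T\setminus W|\le3\ep^2h .
\]
By Markov's inequality and (\ref{spread}), we can fix the colouring and $T$ so that
\[
|V\setminus W|\le10\ep^2n,\qquad|T\setminus W|\le10\ep^2h,\qquad\rk(T)\ge h-\ep r .
\]
Choose $T'\subset T\cap W$ with $|T'|\ge h-2\ep r$ such that the $x_v$, $v\in T'$, are linearly independent.

Let $G'$ be the graph of linked pairs on $T'$. It has $n'\le r$ vertices, and $k:=n'-d-1\ge2\ep r$. Its complement has maximum degree at most $\ep^2r$, whereas
\[
n'-1-f(n',d)=\min\left\{\frac{k+1}2,\frac{k(k+1)}{n'}\right\}\ge4\ep^2r .
\]
By Theorem \ref{mindeg}(a), $G'$ is $d$-rigid for large $n$.

\emph{Step 4: conclusion.} Let $\Lambda:\R^{Kt}\to\R^{d+1}$ have entries algebraically independent over the coordinates of $g$, and put $x'_v=\Lambda x_v$. Then $x'$ is generic on $T'$, and the $x'_v$, $v\in S$, span $\R^{d+1}$ whenever $\rk(S)\ge d+1$.

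Let $w$ be a motion of $(G[C],x')$ whose strain $Z$ has zero diagonal. By (R1), $Z$ is also the strain of a motion $\tilde w$ of $(G[C],x)$. Write $\tilde w_u^j\in\R^K$ for the $j$-th block of $\tilde w_u$. For $u\in V_i$ and $v\in V_j$,
\[
Z_{uv}=\ip{g_u}{\tilde w_v^i}+\ip{\tilde w_u^j}{g_v}.
\]
For $i\ne j$, these blocks form a motion of the bipartite graph between $C\cap V_i$ and $C\cap V_j$. Hence $Z$ vanishes on all linked pairs.

Since $G'$ is $d$-rigid, Lemma \ref{sph} lets us subtract a motion of zero strain and assume that $w=0$ on $T'$. Each $u\in W$ is linked to at least $d+1$ vertices $v\in T'$, and $\ip{w_u}{x'_v}=0$ for each of them. So $w=0$ on $W$.

Suppose that $S=\{u\in C:w_u\ne0\}$ is nonempty. By (\ref{avg}), some $u\in S$ has at most $10\ep^2r+\lambda\le\ep r$ neighbours in $S$. Its neighbours in $C\setminus S$ form a set of rank at least $h-4\ep r\ge d+1$. This forces $w_u=0$, a contradiction. So $Z=0$, and $G[C]$ is $d$-rigid by Lemma \ref{sph}.

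By (\ref{avg}) again, every nonempty subset of $V\setminus C$ contains a vertex with at least $\delta(G)-\ep r\ge d$ neighbours outside that subset. By (R2) we can add the remaining vertices one at a time. Hence $G$ is $d$-rigid. \qed

\section{Proof of Theorem \ref{mindeg}}\label{s2}

Put $k=n-d-1$. Let $H$ be the complement of $G$, with maximum degree $\Delta$. The condition $\delta(G)\ge f(n,d)$ is equivalent to
\begin{equation}\label{comp}
\Delta\le\min\left\{\frac{k+1}2,\frac{k(k+1)}n\right\}.
\end{equation}
If $k=0$, then $G$ is complete and $d$-rigid, so assume $k\ge1$.

Let $\mathcal Z_\rho$ be the set of real symmetric matrices of rank $\rho$ that vanish on the diagonal and on the edges of $G$. Dimensions in this section are those of semialgebraic sets. Put $\phi(s)=s\left(k-\frac{s-1}2\right)$.

\begin{lemma}\label{count}
If $\dim\mathcal Z_\rho\le\phi(\min\{\rho/2,k\})$ for all $1\le\rho\le n$, then $G$ is $d$-rigid.
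\end{lemma}

\begin{proof}
Fix $Z\in\mathcal Z_\rho$ and put $s=\min\{\rho/2,k\}$. A matrix $Q\in\R^{n\times k}$ satisfies $Q^TZQ=0$ exactly when its columns span a totally isotropic subspace of the nondegenerate space $\R^n/\ker Z$. The dimension $j$ of this subspace is at most $s$. Totally isotropic $j$-dimensional subspaces form a family of dimension at most $j(\rho-j)-\binom{j+1}2$. So the matrices $Q$ with a given $j$ have codimension at least
\[
(k-j)(\rho-j)+\binom{j+1}2\ge(k-j)(2s-j)+\binom{j+1}2=\phi(s)+i\left(k-s+\frac{3i-1}2\right),
\]
where $i=s-j\in\{0,\frac12,1,\dots\}$. This is at least $\phi(s)$.

The set of pairs $(Z,Q)$ with $Z\in\mathcal Z_\rho$ and $Q^TZQ=0$ therefore has dimension at most $nk$. Its nonempty fibres over $Q$ have dimension at least 1, because $Z$ can be scaled. So its projection to $\R^{n\times k}$ has dimension less than $nk$. Choose $Q$ of rank $k$ outside these projections for all $\rho$.

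Let the $x_u$ be the rows of an $n\times(d+1)$ matrix whose columns form a basis of $\ker Q^T$. Every strain $Z$ at $x$ satisfies $Q^TZQ=0$. If it vanishes on the diagonal and on the edges of $G$, it is zero by the choice of $Q$. Now apply Lemma \ref{sph}.
\end{proof}

\begin{lemma}\label{rook}
Let $\theta=\sqrt{2n\log n}$ and $\rho=2s$, where $s$ may be a half-integer. Then
\[
\dim\mathcal Z_\rho\le s\cdot\min\left\{2\Delta,\ 2\Delta\left(1-\frac sn\right)+2\theta+1\right\}.
\]
\end{lemma}

\begin{proof}
Order the vertices at random. By Hoeffding's bound and a union bound, we can identify $V$ with $\{1,\dots,n\}$ so that for all $a,b$,
\begin{equation}\label{order}
|N_H(a)\cap[b,n]|\le\Delta\,\frac{n-b+1}n+\theta .
\end{equation}

For $Z\in\mathcal Z_\rho$, let $\rho_{ij}$ be the rank of its upper left $i\times j$ submatrix. The difference $\rho_{ij}-\rho_{i-1,j}\in\{0,1\}$ is nondecreasing in $j$, and likewise for columns. So there is a symmetric set $\Omega$ of $\rho$ positions, at most one in each row and column, with
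\[
\rho_{ij}=\#\{(a,b)\in\Omega:a\le i,\ b\le j\}.
\]
We claim that $Z$ is determined by $\Omega$ and the entries
\begin{equation}\label{rec}
Z_{av},\qquad(a,b)\in\Omega,\quad v\in N_H(a)\cap[b,n].
\end{equation}

We use induction on $i+j$. If $\rho_{ij}=\rho_{i-1,j-1}$, then the upper left $i\times j$ submatrix has the form
\[
\begin{pmatrix}Z'&Z'y\\z^TZ'&z^TZ'y\end{pmatrix},
\]
and its last entry is determined by the others. Otherwise $\Omega$ contains a position $(i,b)$ with $b\le j$, or a position $(j,b)$ with $b\le i$. Then $Z_{ij}=Z_{ji}$ appears in (\ref{rec}) if $ij$ is an edge of $H$, and is zero if not. This proves the claim.

There are finitely many sets $\Omega$, so $\dim\mathcal Z_\rho$ is at most the largest possible number of entries in (\ref{rec}). This number is at most $\rho\Delta$. Since the $\rho$ values of $b$ are distinct, (\ref{order}) also bounds it by $\rho(\Delta+\theta)-\Delta\rho(\rho-1)/(2n)$. The lemma follows.
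\end{proof}

\begin{proof}[Proof of Theorem \ref{mindeg}]
We check the hypothesis of Lemma \ref{count}. If $\rho\ge2k$, then (\ref{comp}) gives
\[
\dim\mathcal Z_\rho\le|E(H)|\le\frac{k(k+1)}2=\phi(k).
\]
So let $\rho=2s$ with $s<k$, and note that $s\le n/2$.

If $k\le n/4$, then $2\Delta\le(k+1)/2\le k-(s-1)/2$, and the first bound of Lemma \ref{rook} suffices. This covers $d\ge3n/4-1$.

Now let $k>n/4$. By the second bound of Lemma \ref{rook} it is enough to show that
\begin{equation}\label{goal}
2\Delta\left(1-\frac sn\right)+2\theta+1\le k-\frac s2 .
\end{equation}
Put $\Delta_1=\min\{k/2,k^2/n\}$ and $\sigma(s)=k-\frac s2-2\Delta_1(1-\frac sn)$. The right side of (\ref{comp}) is at most $\Delta_1+1$. The function $\sigma$ is affine, with
\[
\sigma(0)=k\left(1-\frac{2k}n\right)_+,\qquad\sigma(k)\ge\frac k2\left(1-\frac{2k}n\right)^2 .
\]
In particular $\sigma\ge0$ on $[0,k]$. Also $6\sqrt{n\log n}\ge2\theta+3$ for $n\ge2$.

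In case (a) we have $\Delta\le\Delta_1-2\theta-2$. Since $2(1-s/n)\ge1$, inequality (\ref{goal}) follows from $\sigma(s)\ge0$.

In case (b) we have $1-2k/n\ge8(\log n/n)^{1/4}$. Hence $\sigma\ge8\sqrt{n\log n}\ge2\theta+3$ on $[0,k]$, and (\ref{goal}) follows from $\Delta\le\Delta_1+1$.
\end{proof}

\section{Proof of Theorem \ref{tech}}\label{s3}

The dimension to be estimated does not change when one invertible linear map is applied to all the $W_u$. We first choose this map well, and then study the resolvent. We write $\|\cdot\|_1$ for the trace norm and $\preceq$ for the positive semidefinite order.

\subsection{A change of coordinates}

The following lemma is a version of the finiteness criterion for Brascamp--Lieb inequalities \cite{BCCT}. We include a proof.

\begin{lemma}\label{scale}
Let $\mathcal W$ be a finite family of subspaces of $\R^m$ with weights $c_W\ge0$. Suppose that $\sum_Wc_W\dim(W\cap U)\le L\dim U$ for all subspaces $U$, and let $L'>L$. Then there is a positive definite matrix $D$ such that the orthogonal projections $\Pi_W$ onto $D^{1/2}W$ satisfy $\sum_Wc_W\Pi_W\preceq L'I$.
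\end{lemma}

\begin{proof}
Let the columns of $B_W$ be a basis of $W$. For positive definite $D$, define
\[
F(D)=\sum_Wc_W\log\det(B_W^TDB_W)-L'\log\det D+\Tr D .
\]
At a minimizer the gradient vanishes. Multiplying the gradient by $D^{1/2}$ on both sides gives $\sum_Wc_W\Pi_W=L'I-D$. So it suffices to show that a minimizer exists.

Take a minimizing sequence, with eigenvalues $a_1\le\dots\le a_m$. After passing to a subsequence, the corresponding eigenvectors converge to an orthonormal basis. Let $U_i$ be the span of its first $i$ vectors, and let $I_W=\{i:W\cap U_i\ne W\cap U_{i-1}\}$. In the limit basis, the minor of $B_W$ on the rows $I_W$ is nonzero. By the Cauchy--Binet formula, far enough along the sequence,
\[
\log\det(B_W^TDB_W)\ge\sum_{i\in I_W}\log a_i-O(1).
\]
The numbers $\omega_i=\sum_{W:\,i\in I_W}c_W$ satisfy $0\le\omega_1+\dots+\omega_i\le Li$. Summation by parts gives $\sum_i(\omega_i-L)\log a_i\ge-Lm(\log a_m)_+$. Therefore
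\[
F(D)\ge\sum_i\big(a_i-(L'-L)\log a_i\big)-Lm(\log a_m)_+-O(1).
\]
So the $a_i$ stay in a compact subset of $(0,\infty)$, and the infimum is attained.
\end{proof}

We apply Lemma \ref{scale} with $c_W=\sum_u\P(W_u=W)$. By (\ref{stab}), we may assume that the orthogonal projections $\Pi_u$ onto $W_u$ satisfy
\begin{equation}\label{iso}
\sum_u\E\Pi_u\preceq(1-\ep/2)KI_m .
\end{equation}
Put $h_u=\dim W_u$. Taking traces gives $\sum_u\E h_u\le Km$.

\subsection{Estimates of the quadratic forms}

Let the columns of $B_u$ be an orthonormal basis of $W_u$. Put $\Phi_u=q_u\otimes B_u$ and $\Phi=[\Phi_1,\dots,\Phi_a]$. We have to bound $\E\dim\ker\Phi$. For $0<\eta\le1$, define
\[
R=(\Phi\Phi^T+\eta I)^{-1},\qquad R^{(u)}=(\Phi\Phi^T-\Phi_u\Phi_u^T+\eta I)^{-1}.
\]
We regard these as $K\times K$ arrays of $m\times m$ blocks, and write $\tau(R)=K^{-1}\sum_iR_{ii}$. The matrix $S=\tau(R)$ is our Stieltjes transform, evaluated at $-\eta$. The matrix-valued quadratic form
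\[
M_u=(q_u\otimes I_m)^TR^{(u)}(q_u\otimes I_m)
\]
takes the place of the scalar one in \cite{CX}. Both $S$ and $M_u$ are positive definite with norm at most $1/\eta$.

\begin{lemma}\label{quad}
For every $u$ we have $\E\|(M_u-S)B_u\|_1\le3\eta^{-1}K^{-1/2}\,\E h_u$.
\end{lemma}

\begin{proof}
Every coordinate of $q_u$ has square $1/K$, so
\[
Z_u:=M_u-\tau(R^{(u)})=\sum_{i<j}q_{ui}q_{uj}\big(R^{(u)}_{ij}+R^{(u)}_{ji}\big).
\]
The vector $q_u$ is independent of $R^{(u)}$ and $B_u$. Averaging over it and using (\ref{four}),
\[
\E_{q_u}\|Z_uB_u\|_F^2=\frac1{K^2}\sum_{i<j}\big\|(R^{(u)}_{ij}+R^{(u)}_{ji})B_u\big\|_F^2\le\frac2{K^2}\big\|R^{(u)}(I_K\otimes B_u)\big\|_F^2\le\frac{2h_u}{K\eta^2}.
\]
As $Z_uB_u$ has rank at most $h_u$, we get $\E_{q_u}\|Z_uB_u\|_1\le\sqrt2\,h_u/(\eta\sqrt K)$.

Next, $R^{(u)}-R$ is positive semidefinite, with rank at most $h_u$ and norm at most $1/\eta$. Hence
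\[
\|\tau(R^{(u)})-S\|_1=\frac1K\Tr(R^{(u)}-R)\le\frac{h_u}{K\eta}.
\]
Adding the two bounds proves the lemma.
\end{proof}

For positive semidefinite $M$, put $T_u(M)=(I+B_u^TMB_u)^{-1}$. This matrix has norm at most 1, so
\begin{equation}\label{lip}
\|T_u(M_u)-T_u(S)\|_1\le\|(M_u-S)B_u\|_1 .
\end{equation}

\begin{lemma}\label{sce}
We have
\begin{equation}\label{self}
I_m=\eta S+\frac1K\sum_uSB_uT_u(S)B_u^T+\mathcal E,\qquad\text{where}\quad\E\|\mathcal E\|_1\le\frac{6m}{\eta^2\sqrt K}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Phi_u^TR^{(u)}\Phi_u=B_u^TM_uB_u$, the resolvent identity gives
\begin{equation}\label{schur}
R\Phi_u=R^{(u)}\Phi_uT_u(M_u).
\end{equation}
Hence $\tau(R\Phi_u\Phi_u^T)=K^{-1}M_uB_uT_u(M_u)B_u^T$. Applying $\tau$ to $I=\eta R+\sum_uR\Phi_u\Phi_u^T$, we obtain
\[
I_m=\eta S+\frac1K\sum_uM_uB_uT_u(M_u)B_u^T .
\]
By (\ref{lip}), replacing $M_u$ by $S$ changes the $u$-th summand by at most $(1+\eta^{-1})\|(M_u-S)B_u\|_1$ in trace norm. Now use Lemma \ref{quad} and $\sum_u\E h_u\le Km$.
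\end{proof}

\subsection{Proof of Theorem \ref{tech}}

Put $\Theta=K^{-1}\sum_u\Tr T_u(S)$ and $P=(I+S)^{-1}$. Multiply (\ref{self}) by $P$ and take the trace. Since $0\preceq PS\preceq I$ and $\|P\|\le1$,
\begin{equation}\label{one}
\Tr P\le\eta m+\Theta+\|\mathcal E\|_1 .
\end{equation}
By the Schur complement formula, the inverse of a compression of a positive definite matrix is at most the compression of its inverse. Thus $T_u(S)\preceq B_u^TPB_u$. With (\ref{iso}) this gives
\begin{equation}\label{two}
\Theta\le\frac1K\Tr\Big(P\sum_u\Pi_u\Big)\le\Big(1-\frac\ep2\Big)\Tr P+\frac1K\Big\|\sum_u(\Pi_u-\E\Pi_u)\Big\|_1 .
\end{equation}
By independence, $\E\|\sum_u(\Pi_u-\E\Pi_u)\|_F^2\le\sum_u\E h_u\le Km$. So the last term of (\ref{two}) has expectation at most $m/\sqrt K$. Combining (\ref{one}) and (\ref{two}), and choosing $\eta=K^{-1/6}$, we obtain
\[
\E\Theta\le\frac{2m}\ep\Big(\eta+\frac7{\eta^2\sqrt K}\Big)=16\,\ep^{-1}K^{-1/6}m .
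\]

Finally, $I-\Phi^TR\Phi=\eta(\Phi^T\Phi+\eta I)^{-1}$ is positive semidefinite and acts as the identity on $\ker\Phi$. By (\ref{schur}), its diagonal blocks are the matrices $T_u(M_u)$. Therefore (\ref{lip}) and Lemma \ref{quad} give
\[
\E\dim\ker\Phi\le\sum_u\E\Tr T_u(M_u)\le K\,\E\Theta+3K^{2/3}m\le19\,\ep^{-1}K^{5/6}m .
\]
This proves Theorem \ref{tech}. \qed

\end{document}
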